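\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}

\newcommand\A{{\mathbf A}}
\newcommand\G{{\mathbf G}}
\newcommand\Z{{\mathbf Z}}
\newcommand\Q{{\mathbf Q}}
\newcommand\C{{\mathbf C}}
\newcommand\F{{\mathbf F}}
\newcommand\one{{\mathbf 1}}
\newcommand\calS{{\mathcal S}}
\newcommand\calT{{\mathcal T}}
\newcommand\calO{{\mathcal O}}
\newcommand\SH{\operatorname{\sf SH}}
\newcommand\DM{\operatorname{\sf DM}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\St{\operatorname{St}}
\newcommand\Rel{\operatorname{Rel}}
\newcommand\Conf{\operatorname{Conf}}
\newcommand\colim{\operatorname*{colim}}
\newcommand\Sus{\Sigma^{\infty}_{+}}
\newcommand{\cs}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
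\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Every motive is a summand of a graph motive]
{Every motive is a summand of a graph motive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite connected graph, and let $X_G$ be the complement
of the hypersurface defined by its spanning tree polynomial.  Belkale
and Brosnan disproved a conjecture of Kontsevich by showing that the
classes of the $X_G$ span a localization of the Grothendieck ring of
schemes over $\Z$.  We prove a universality theorem for the objects
themselves rather than for their classes: up to suspension and Tate
twist, every compact motivic spectrum over $\Z$ is a direct summand of
the suspension spectrum of a single $X_G$.  It follows that every
integral Chow motive over $\Q$, every rational geometric motive over
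$\Q$, and the stable homotopy type of every finite complex splits off
a graph hypersurface complement.  The proof shows that imposing a rank
condition on a configuration of vectors amounts to choosing one
summand in a stable splitting.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kontsevich's Conjecture}
Attach a variable $x_e$ to each edge of a finite connected graph $G$
with edge set $E$.  Summing over the spanning trees $\tau$ of $G$
gives two polynomials,
\begin{equation}
Q_G=\sum_{\tau}\prod_{e\in\tau}x_e,\qquad
P_G=\sum_{\tau}\prod_{e\notin\tau}x_e .
\end{equation}
As in \cite{bb}, we denote by $X_G$ and $Y_G$ the open subschemes of
$\A^E_{\Z}$ on which $Q_G$ and $P_G$, respectively, are invertible.
We write $X_G^+$ and $Y_G^+$ for their intersections with the torus
$\G_m^E$.  The substitution $x_e\mapsto 1/x_e$ identifies $X_G^+$ with
$Y_G^+$.

These schemes carry the integrands of massless Feynman integrals.
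Since the integrals known at the time were multiple zeta values,
Kontsevich expected their motives to be of Tate type, and he
conjectured that $\#Y_G(\F_q)$ is always a polynomial in $q$.  By a
result of Stanley \cite{stanley}, it is equivalent to ask this of the
$X_G$.  Belkale and Brosnan \cite{bb} proved that the conjecture fails
completely.  Once the functions $q^n-q$ with $n>1$ are inverted, the
counting function of any scheme of finite type over $\Z$ is a
$\Z[q]$-linear combination of those of the $X_G$.  They note that the
same holds in the Grothendieck ring.

This theorem is often summarized by saying that the motives of graph
hypersurfaces are arbitrarily complicated.  What it provides, however,
is an identity among virtual classes, which involves many graphs and
has denominators.  Such an identity does not see extensions of
motives, torsion in singular cohomology, or cohomology operations, and
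it gives no maps between a given motive and the motive of a graph.
Our purpose is to show that the summary is literally true.

\subsection{Motivic Spectra and the Main Theorem}
Let $\SH(R)$ be the stable motivic homotopy category of Morel and
Voevodsky over a ring $R$.  A smooth $R$-scheme $X$ has a suspension
spectrum $\Sus X$ in this category.  It determines the motive of $X$,
its higher Chow groups, its homotopy $K$-theory and, when $R\subset\C$,
the stable homotopy type of $X(\C)$.  There are invertible suspension
functors $\Sigma^{a,b}$ for $a,b\in\Z$, which act on motives by
$M\mapsto M(b)[a]$.  The {\em compact} objects of $\SH(R)$ are those
obtained from the $\Sigma^{a,b}\Sus X$, with $X$ of finite type, by
taking finitely many cones and direct summands.

\begin{definition}
We write $F\preceq F'$, and say that $F$ {\em splits off} $F'$, if
$\Sigma^{a,b}F$ is a direct summand of $F'$ for some $a,b\in\Z$.  We
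use the same language for motives.
\end{definition}

This relation is transitive.  Recall that an {\em apex} of a graph is
a vertex adjacent to all the others.

\begin{theorem}\label{th:main}
Let $F$ be a compact object of $\SH(\Z)$.
\begin{enumerate}
\item[(a)] There is a simple graph $G$ with an apex such that
$F\preceq\Sus X_G$.
\item[(b)] There is a graph $G$ such that $F\preceq\Sus Y_G^+$.
\item[(c)] There is a graph $G$ such that $F$ lies in the thick
subcategory generated by the spectra $\Sigma^{a,b}\Sus Y_G$.
\end{enumerate}
The same statements hold in $\SH(k)$ for every field $k$ which is
algebraic over its prime field.
\end{theorem}

No integers are inverted in the theorem.  A suspension cannot be
avoided: $H^1(X_G(\C),\Q)$ is of Tate type, so the spectrum of an
elliptic curve over $\Q$ is never itself a summand of $\Sus X_G$.

\subsection{Consequences}
The first consequence is the statement in the title.

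\begin{corollary}\label{co:motives}
Let $k$ be algebraic over its prime field.  Every Chow motive over $k$
with integral coefficients splits off some $M(X_G)$ in $\DM(k,\Z)$.
Every geometric motive in $\DM(k,\Q)$ splits off some $M(X_G)$ in
$\DM(k,\Q)$.
\end{corollary}

The second concerns the complex points alone.

\begin{corollary}\label{co:topology}
For every finite CW complex $K$ there is a graph $G$ such that a
suspension of $K$ is a stable wedge summand of $X_G(\C)_+$.  In
particular, every finite abelian group is a direct summand of some
$H^i(X_G(\C),\Z)$.
\end{corollary}

Finally, a property which passes to summands and suspensions holds for
all smooth varieties as soon as it holds for the $X_G$.  We record
three instances.

\begin{corollary}\label{co:conjectures}
Each of the following conjectures is equivalent to its special case
for the schemes $X_G$.
\begin{enumerate}
\item[(a)] {\em (Bass.)} The groups $K_n(X)$ are finitely generated
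for every regular separated scheme $X$ of finite type over $\Z$.
\item[(b)] {\em (Beilinson's Hodge conjecture over
$\overline{\Q}\subset\C$; see \cite{jannsen}.)} For every smooth
variety $X$ over $\overline{\Q}$ and all $i,j$, the cycle map
$$
H^i_{\mathcal M}(X,\Q(j))\to
\Hom_{\rm MHS}\bigl(\Q(-j),H^i(X(\C),\Q)\bigr)
$$
is surjective.
\item[(c)] Every geometric motive in $\DM(k,\Q)$ is Schur finite.
Here $k$ is any fixed field algebraic over its prime field.
\end{enumerate}
\end{corollary}

Thus Bass's conjecture is a statement about the rings
$\Z[x_e][1/Q_G]$.  Conjecture (b) contains the usual Hodge conjecture
for smooth projective varieties defined over $\overline{\Q}$.

\subsection{Earlier Work}
The motives attached to Feynman integrals were defined by Bloch,
Esnault and Kreimer \cite{bek}.  Explicit counterexamples to
Kontsevich's conjecture were found by Doryn \cite{doryn} and Schnetz
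\cite{schnetz}, and Brown and Schnetz \cite{bs} found a graph whose
point count involves a K3 surface.  Aluffi and Marcolli \cite{am}
showed that the theorem of \cite{bb} is false in the unlocalized
Grothendieck ring.  Theorem~\ref{th:main} does not follow from the
theorem of \cite{bb}.  Nor does it formally imply that theorem, since
we do not identify the complementary summand.

From \cite{bb} and \cite{stanley} we take the passage from graphs with
an apex to symmetric matrices.  From \cite{bb} we also take the plan
of reaching arbitrary schemes through configurations of vectors, by
the method of von Staudt and Mn\"ev \cite{mnev}.  The splittings of
Section~\ref{sec:reduction} are in the spirit of Miller's stable
splitting of Stiefel manifolds \cite{miller}.  In
Section~\ref{sec:models} we use the deformation to the normal cone as
a smooth model of a homotopy pushout.  Asok, Dubouloz and
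{\O}stv{\ae}r \cite{ado} used it in a similar way to model
suspensions.

We mention what is not proved here.  For $Y_G$ itself we obtain only
the generation statement (c), and not a direct summand.  Our graphs
are dense, and are not graphs of $\phi^4$ theory.  The theorem also
does not determine which real numbers are obtained by integrating over
the particular chain used in Feynman integrals.

\subsection{Overview}
For a scheme $X$, possibly singular, let $\cs{X}$ be the spectrum
which represents its cohomology with compact supports.  Given $F$, we
construct a chain
\begin{equation}\label{eq:chain}
F\preceq\cs{X}\preceq\cs{W}\preceq\cs{\Rel(\calT)}
\preceq\cs{\St(\calS)}\preceq\Sus X_G .
\end{equation}
We explain it from right to left.

The scheme $\St(\calS)$ consists of the rectangular matrices with a
prescribed pattern of zeros and with independent rows.  Such a matrix
can be completed to an invertible symmetric matrix, and this makes
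$\St(\calS)$ a retract of some $X_G$ up to homotopy
(Section~\ref{sec:matrixtree}).

The scheme $\Rel(\calT)$ parametrizes configurations of vectors in
$\A^3$ together with linear relations having prescribed supports.  It
arises from the matrices whose rank drops by three, which are among
those removed in forming $\St(\calS)$.  We show in
Section~\ref{sec:reduction} that the relevant boundary maps are split
injective.

A relation contributes an extra affine line exactly where the vectors
in its support are dependent.  This line splits the spectrum into a
dependent part and an independent part, and we may keep either one
(Section~\ref{sec:matroids}).  The splitting takes the place of the
Vandermonde determinant inverted in \cite{bb}.  It lets us isolate a
configuration space $W$ which is the product of a torus with any given
affine scheme $X$.

Lastly, every compact spectrum splits off some affine scheme
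(Section~\ref{sec:models}).  The pieces are assembled in
Section~\ref{sec:proofs}.

\section{Preliminary Results}\label{sec:prelim}

Schemes are separated and of finite type over $\Z$ unless another base
is named.  Vectors over a scheme are called independent if they are
linearly independent over every residue field.  They then form a basis
of a subbundle.

\subsection{Compact Supports}
For $f:X\to\Spec\Z$ put $\cs{X}=f_!\one_X\in\SH(\Z)$.  We use the
following standard consequences of the formalism of six operations; see
\cite{ayoub}, \cite[Theorem 2.4.50]{cd} and \cite{hoyois}.

\begin{enumerate}
\item[(P1)] $\cs{X}$ is covariant for open immersions and
contravariant for proper maps.  The two functorialities commute in
cartesian squares, and both are compatible with change of the base
scheme.
\item[(P2)] If $Z\subset X$ is closed with complement $U$, then
$\cs{U}\to\cs{X}\to\cs{Z}$ is a cofiber sequence.  In particular
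$\cs{X}$ depends only on $X_{\rm red}$.
\item[(P3)] $\cs{X\times Y}\cong\cs{X}\otimes\cs{Y}$.
\item[(P4)] If $X$ is smooth and its tangent bundle is trivial of rank
$d$, then $\Sus X\cong\Sigma^{2d,d}\cs{X}$.  This isomorphism is
compatible with the inclusion of open subschemes of $X$.
\end{enumerate}
By (P3) and (P4), $\cs{X\times\A^1}\cong\Sigma^{-2,-1}\cs{X}$.

\subsection{Three Splittings}
By (P4), the map $\cs{\G_m}\to\cs{\A^1}$ is a suspension of the map
$\Sus\G_m\to\Sus\A^1=\one$, and the point $1\in\G_m$ gives a section
of the latter.  Hence, for every $B$ and every $r$,
\begin{equation}\label{eq:section}
\cs{B\times\G_m^r}\to\cs{B\times\A^r}\quad\text{has a section.}
\end{equation}
The splittings in Sections~\ref{sec:reduction} and~\ref{sec:matroids}
all come from this observation.

\begin{lemma}\label{le:sandwich}
If $U$ is an open subscheme of $B\times\A^r$ containing
$B\times\G_m^r$, then $\cs{B}\preceq\cs{U}$.
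\end{lemma}
\begin{proof}
The map (\ref{eq:section}) factors through $\cs{U}$.
\end{proof}

\begin{lemma}\label{le:remove}
Let $Z\subset B\times\A^1$ be a closed subscheme which is finite over
$B$, and let $U$ be its complement.  Then
$$
\cs{U}\cong\cs{B\times\A^1}\oplus\cs{Z}[-1].
$$
In particular, both $\cs{B}$ and $\cs{Z}$ split off $\cs{U}$.
\end{lemma}
\begin{proof}
By (P2) it is enough to show that the restriction
$\cs{B\times\A^1}\to\cs{Z}$ is null.  When $Z=B\times\{0\}$, this
follows from (\ref{eq:section}).  In general, consider
$$
Z\times\A^1\to(B\times\A^1)\times\A^1,\qquad
((b,t),s)\mapsto((b,st),s).
$$
This is a finite morphism of schemes over the $s$-line.  It induces a
map in $\SH(\A^1)$ between the pullbacks of $\cs{B\times\A^1}$ and
$\cs{Z}$.  The pullback functor $\SH(\Z)\to\SH(\A^1)$ is fully
faithful, so the fibers of this map at $s=1$ and $s=0$ agree.  The
first fiber is the restriction in question.  The second factors
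through the null map $\cs{B\times\A^1}\to\cs{B\times\{0\}}$.
\end{proof}

\begin{lemma}\label{le:fin}
Let $Z\subset B$ be closed, and let $B'$ be the closed subset
$(B\times\{0\})\cup(Z\times\A^1)$ of $B\times\A^1$.  Then
$$
\cs{B'}\cong\cs{B-Z}\oplus\cs{Z\times\A^1}.
$$
In particular, both $\cs{B-Z}$ and $\cs{Z}$ split off $\cs{B'}$.
\end{lemma}
\begin{proof}
The subset $Z\times\A^1$ is closed in $B'$, and its complement is
$B-Z$.  So it suffices to find a section of
$\cs{B'}\to\cs{Z\times\A^1}$.  Now $Z\times\G_m$ is open in $B'$.  By
(P1), the composite
$$
\cs{Z\times\G_m}\to\cs{B'}\to\cs{Z\times\A^1}
$$
is the map (\ref{eq:section}), which has a section.
\end{proof}

\section{Patterns and the Matrix Tree Theorem}\label{sec:matrixtree}

Let $\Gamma$ be a simple graph, and let $\Gamma^*$ be obtained from it
by adjoining an apex.  By the Matrix-Tree theorem, $Q_{\Gamma^*}$ is
the determinant of the weighted Laplacian of $\Gamma^*$ with the row
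and column of the apex deleted.  The edges at the apex make the
diagonal entries of this matrix independent variables.  This gives the
following description, due to Stanley.

\begin{theorem}[\cite{stanley}, {\cite[Theorem 4.2]{bb}}]
\label{th:stanley}
$X_{\Gamma^*}$ is isomorphic to the scheme of invertible symmetric
matrices $M$, indexed by the vertices of $\Gamma$, such that
$M_{vw}=0$ whenever $v$ and $w$ are distinct and not adjacent.
\end{theorem}

We use it to replace symmetric matrices by rectangular ones.

\begin{definition}
A {\em pattern} on $P=\{1,\ldots,r\}$ is a finite family $\calS$ of
subsets of $P$, in which repetitions are allowed.  Let $\Mat(\calS)$
be the affine space of matrices $C=(C_{jS})$, with rows indexed by $P$
and columns by $\calS$, such that $C_{jS}=0$ for $j\notin S$.  Let
$\St(\calS)\subset\Mat(\calS)$ be the open subscheme where the rows
are independent.
\end{definition}

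\begin{proposition}\label{pr:retract}
Suppose that every singleton $\{j\}\subset P$ occurs in $\calS$.  Then
there is a simple graph $G$ with an apex and with $\#\calS+r+1$
vertices such that $\cs{\St(\calS)}\preceq\Sus X_G$.
\end{proposition}
\begin{proof}
Set aside one copy of each singleton, and let $\calS'$ be the rest of
the family.  A point of $\Mat(\calS)$ is then a block matrix
$C=(D\ \ C')$, with $D$ a diagonal $r\times r$ matrix and
$C'\in\Mat(\calS')$.

Let $P'$ be a second copy of $P$.  Define $\Gamma$ on the vertex set
$P\sqcup\calS'\sqcup P'$ by joining $j\in P$ to $S\in\calS'$ when
$j\in S$, and by joining every two vertices of $\calS'\sqcup P'$.  Put
$G=\Gamma^*$.  By Theorem~\ref{th:stanley}, $X_G$ is the scheme of all
invertible symmetric matrices whose first $r$ rows have the form
$(D\ \ C'\ \ 0)$.  These rows are independent, so they define a
morphism
$$
\rho:X_G\to\St(\calS).
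$$

Following Jouanolou \cite{jouanolou}, let $J$ be the scheme of triples
$(C,R_1,R_2)$ with $C\in\Mat(\calS)$ and $DR_1+C'R_2=I_r$.  The
projection $\pi:J\to\St(\calS)$ is a torsor under a vector bundle, so
$\Sus\pi$ is an isomorphism.  On $J$ define
$$
M_0=\begin{pmatrix} D&C'&I\\ C'^{\,t}&I&0\\ I&0&0\end{pmatrix},
\qquad
g=\begin{pmatrix} I&0&-R_1\\ 0&I&-R_2\\ 0&0&I\end{pmatrix},
\qquad M=g^tM_0\,g .
$$
The matrix $M$ is symmetric and has determinant $\pm1$.  The first
block row of $g^t$ is $(I\ \ 0\ \ 0)$.  Hence the first block row of
$M$ is
$$
(D\ \ C'\ \ I)\,g=(D\ \ C'\ \ I-DR_1-C'R_2)=(D\ \ C'\ \ 0).
$$
Thus $M$ is a morphism $J\to X_G$ with $\rho\circ M=\pi$.  It follows
that $\Sus\St(\calS)$ is a direct summand of $\Sus X_G$.  Since
$\St(\calS)$ is open in an affine space, (P4) finishes the proof.
\end{proof}

\section{Reduction to Relation Schemes}\label{sec:reduction}

From now on $r\geq3$.  Let $\Conf$ be the affine space of
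configurations $(p_j)_{j\in P}$ of vectors in $\A^3$ in which
$p_1,p_2,p_3$ are the standard basis vectors.

\begin{definition}
For a pattern $\calT$ on $P$, the {\em relation scheme} $\Rel(\calT)$
is the closed subscheme of $\Conf\times\Mat(\calT)$ defined by
$$
\sum_{j\in S}C_{jS}\,p_j=0\qquad\text{for all $S\in\calT$}.
$$
For a locally closed subscheme $W\subset\Conf$, we write
$\Rel_W(\calT)$ for the preimage of $W$ in $\Rel(\calT)$.
\end{definition}

\begin{proposition}\label{pr:reduction}
Let $\calS$ be obtained from $\calT$ by adjoining the $r$ sets
$$
S_1=\{1\},\quad S_2=\{1,2\},\quad S_3=\{1,2,3\},\quad
S_j=\{1,2,3,j\}\ \ (4\leq j\leq r).
$$
Then $\cs{\Rel(\calT)}\preceq\cs{\St(\calS)}$.
\end{proposition}
\begin{proof}
For $0\leq i\leq3$, let $R(i)$ be the scheme of pairs $(C,\xi)$ with
the following properties: $C\in\Mat(\calS)$; $\xi$ is an $i\times r$
matrix with $\xi_{aa}=1$ and with $\xi_{ab}=0$ for $b<a$; and
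$\xi C=0$.  Let $R(i,m)\subset R(i)$ be the open subscheme where the
rows $m+1,\ldots,r$ of $C$ are independent.  Thus $R(0,0)=\St(\calS)$.
We first show that
\begin{equation}\label{eq:step}
\cs{R(i+1,i+1)}\preceq\cs{R(i,i)}\qquad\text{for $i=0,1,2$.}
\end{equation}

The scheme $R(i,i)$ is open in $R(i,i+1)$.  Its complement is the
locus where row $i+1$ of $C$ is a linear combination of the later
rows.  As those rows are independent, the combination is unique, and
to give it is the same as to give one more row of $\xi$.  So
forgetting the last row of $\xi$ is a closed immersion
$$
R(i+1,i+1)\to R(i,i+1)
$$
with complement $R(i,i)$.

Now consider the column $S_{i+1}$ of $C$, and let
$t=C_{i+1,S_{i+1}}$.  This column is zero below row $i+1$, so it plays
no part in the open condition defining $R(i,i+1)$.  The equation
$\xi C=0$ imposes $i$ linear conditions on it.  Since the first $i$
columns of $\xi$ form a unitriangular matrix, these conditions
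determine the first $i$ entries of the column and leave $t$ free.
Hence
$$
R(i,i+1)\cong B\times\A^1,
$$
where $t$ is the coordinate on $\A^1$, and $B$ parametrizes $\xi$ and
the other columns.  On $R(i+1,i+1)$, the product of the last row of
$\xi$ with the column $S_{i+1}$ equals $t$, so $t=0$ there.  Thus
$R(i+1,i+1)$ is closed in $B\times\{0\}$, and Lemma~\ref{le:remove}
gives (\ref{eq:step}).

It remains to compare $R(3,3)$ with $\Rel(\calT)$.  On $R(3)$ write
$\xi=\nu\cdot(p_1\ \cdots\ p_r)$, where $\nu$ is the unitriangular
matrix formed by the first three columns of $\xi$.  Then
$(p_j)\in\Conf$, and $\xi C=0$ says that $\sum_jC_{jS}\,p_j=0$ for
every $S\in\calS$.  This forces the columns $S_1,S_2,S_3$ to vanish.
For $j\geq4$ it determines the column $S_j$ in terms of the free entry
$t_j=C_{jS_j}$.  Therefore
$$
R(3)\cong\bigl(\Rel(\calT)\times\A^3\bigr)\times\A^{r-3},
$$
where $\A^3$ parametrizes $\nu$ and the $t_j$ are the coordinates on
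$\A^{r-3}$.  The minor of $C$ on the rows $4,\ldots,r$ and the columns
$S_4,\ldots,S_r$ is $t_4\cdots t_r$.  So the open subscheme $R(3,3)$
contains the locus where all the $t_j$ are invertible.  By
Lemma~\ref{le:sandwich}, $\cs{\Rel(\calT)}\preceq\cs{R(3,3)}$.
\end{proof}

\section{Representation Spaces of Matroids}\label{sec:matroids}

\subsection{Imposing a Rank Condition}
We now cut $\Conf$ down by matroid conditions, one at a time.

\begin{definition}
Let $W\subset\Conf$ be locally closed.  A subset $S\subset P$ is a
{\em test} for $W$ if it has an element $j$ such that the vectors
$p_i$ with $i\in S-\{j\}$ are independent on $W$.  The two {\em
outcomes} of the test are the closed subscheme of $W$ where $p_j$ lies
in the span of these vectors, and its open complement.  We call them
the {\em dependent} and the {\em independent} outcome.
\end{definition}

For example, every singleton $\{j\}$ is a test, and its outcomes are
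$p_j=0$ and $p_j\neq0$.

\begin{lemma}\label{le:test}
Let $S$ be a test for $W$, and let $W'$ be either of its outcomes.
Then, for every pattern $\calT$,
$$
\cs{\Rel_{W'}(\calT)}\preceq\cs{\Rel_W(\calT\sqcup\{S\})}.
$$
\end{lemma}
\begin{proof}
Put $B=\Rel_W(\calT)$, and let $Z\subset B$ be the preimage of the
dependent outcome.  Let $\bar p_j$ be the image of $p_j$ in the
quotient of $\calO_B^3$ by the subbundle spanned by the $p_i$ with
$i\in S-\{j\}$.  A relation supported on $S$ is determined by its
coefficient $t=C_{jS}$, and a given $t$ extends to a relation exactly
when $t\bar p_j=0$.  So $\Rel_W(\calT\sqcup\{S\})$ is the closed
subscheme of $B\times\A^1$ defined by $t\bar p_j=0$.  Its underlying
set is $(B\times\{0\})\cup(Z\times\A^1)$, and Lemma~\ref{le:fin}
applies.
\end{proof}

\begin{corollary}\label{co:tests}
Let $\Conf=W_0\supset W_1\supset\cdots\supset W_N$, where $W_i$ is an
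outcome of a test $T_i$ for $W_{i-1}$.  Then
$\cs{W_N}\preceq\cs{\Rel(\calT)}$ for $\calT=(T_1,\ldots,T_N)$.
\end{corollary}
\begin{proof}
By the lemma, $\cs{\Rel_{W_i}(T_{i+1},\ldots,T_N)}$ splits off
$\cs{\Rel_{W_{i-1}}(T_i,\ldots,T_N)}$ for each $i$.
\end{proof}

\subsection{The Construction of von Staudt}
An {\em elementary presentation} of an affine scheme $X$ consists of
the constants $x_0=0$ and $x_1=1$, of $n$ unknowns
$x_2,\ldots,x_{n+1}$, and of $m$ equations defining $X$, each of the
form
$$
x_i+x_j=x_l\qquad\text{or}\qquad x_ix_j=x_l .
$$
Every affine scheme of finite type over $\Z$ has one.  Indeed, write
each defining equation as an equality of two polynomials with
nonnegative coefficients, and introduce an unknown for each
intermediate result in the evaluation of the two sides.

The next construction is classical \cite{mnev}.  We give it in full
because we need every condition in it to be the outcome of a test,
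even where some of the points coincide.

\begin{proposition}\label{pr:staudt}
Let $X$ have an elementary presentation with $n$ unknowns and $m$
equations, and put $r=n+2m+7$.  There is a sequence of $r+2n+7m+11$
tests, which includes all the singletons, and there is a choice of
outcomes, such that the last outcome $W$ is isomorphic to the product
of $X$ with a split torus.
\end{proposition}
\begin{proof}
Call the standard basis vectors $a$, $b$ and $o$.  The remaining
vectors of the configuration are $u$, $w$, one vector $d_i$ for each
unknown $x_i$, and $2m+2$ auxiliary vectors.  We also put $d_0=o$ and
$d_1=u$.  In each triple listed below, the first two vectors are
independent because of the conditions already imposed.  So each triple
is a test.

(1) Require every vector to be nonzero.  This uses $r$ tests.

(2) Require $\{a,b,u\}$, $\{a,o,u\}$ and $\{b,o,u\}$ to be
independent.  The three coordinates of $u$ are then units.  Divide the
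coordinates of each vector other than $a,b,o$ by the corresponding
coordinates of $u$.  This affects none of the conditions, because
$a,b,o$ are eigenvectors of every diagonal matrix.  So, after
splitting off a factor $\G_m^3$, we may assume that $u=(1,1,1)$.

(3) For each unknown $x_i$, require $\{a,b,d_i\}$ to be independent
and $\{o,u,d_i\}$ to be dependent.  Then $d_i$ is a unit multiple of
$(x_i,x_i,1)$, where $x_i$ is now a free coordinate.  The same formula
holds for $d_0$ and $d_1$.

(4) An auxiliary vector $q$ is given a type $[i,j]$ by requiring
$\{a,b,q\}$ to be independent, and $\{b,d_i,q\}$ and $\{a,d_j,q\}$ to
be dependent.  These three conditions say that $q$ is a unit multiple
of $(x_i,x_j,1)$.  Below, each occurrence of a symbol $[i,j]$ denotes
a new auxiliary vector of that type.

(5) Require $\{a,b,w\}$ and $\{[1,0],[0,1],w\}$ to be dependent.
Since $w$ is nonzero, it is then a unit multiple of $(1,-1,0)$.

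(6) For each equation $x_i+x_j=x_l$, require $\{w,[l,0],[i,j]\}$ to be
dependent.  For each equation $x_ix_j=x_l$, require
$\{o,[1,i],[j,l]\}$ to be dependent.  Up to units, the determinants
of these triples are
$$
\begin{vmatrix}1&-1&0\\ x_l&0&1\\ x_i&x_j&1\end{vmatrix}
=x_l-x_i-x_j,\qquad
\begin{vmatrix}0&0&1\\ 1&x_i&1\\ x_j&x_l&1\end{vmatrix}
=x_l-x_ix_j .
$$

After step (5) we have the product of $\Spec\Z[x_2,\ldots,x_{n+1}]$
with a split torus, which records the units.  Step (6) imposes exactly
the equations of $X$.  The number of tests is
$r+3+2n+3(2m+2)+2+m$, as claimed.
\end{proof}

This already proves the main theorem for affine schemes, with an
explicit graph.

\begin{theorem}\label{th:schemes}
Let $X$ be an affine scheme over $\Z$ having an elementary
presentation with $n$ unknowns and $m$ equations.  There is a simple
graph $G$ with an apex and with $5n+13m+33$ vertices such that
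$\cs{X}\preceq\Sus X_G$.
\end{theorem}
\begin{proof}
Let $W$ and the pattern of tests $\calT$ be given by
Proposition~\ref{pr:staudt}.  Form $\calS$ as in
Proposition~\ref{pr:reduction}; it contains all the singletons.
Lemma~\ref{le:sandwich}, Corollary~\ref{co:tests},
Proposition~\ref{pr:reduction} and Proposition~\ref{pr:retract} give,
in this order, the last four relations of (\ref{eq:chain}).  The
number of vertices is
$$
\#\calS+r+1=3r+2n+7m+12=5n+13m+33.\qedhere
$$
\end{proof}

\begin{example}
The curve $y^2+y=x^3$ has an elementary presentation with the five
unknowns $x,y,x^2,x^3,y^2$ and four equations.  So there is an
explicit graph $G$ on $110$ vertices such that the first cohomology
of this elliptic curve is, up to a Tate twist, a direct summand of a
homology group of $X_G$.
\end{example}

\section{Smooth Models of Compact Spectra}\label{sec:models}

In this section the base $R$ is $\Z$ or a field.  The notation
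$\cs{X}$ and the properties (P1)--(P4) carry over.  To pass from
schemes to arbitrary compact spectra, we need a smooth affine
substitute for the cone of a morphism.  It has to be functorial, so
that it can be iterated.

\subsection{Cones}
Let $Z\subset U$ be a closed immersion of smooth affine schemes, with
ideal $I$.  Its deformation to the normal cone
\cite[Chapter 5]{fulton} is
$$
D(U,Z)=\Spec\calO(U)[t,\,t^{-1}I].
$$
This is an affine scheme which is smooth over the $t$-line.  Its
restriction to $t\neq0$ is $U\times\G_m$, and its fiber at $t=0$ is
the normal bundle $N$ of $Z$.  It is functorial for all morphisms of
pairs $(U,Z)\to(U',Z')$.  In particular, it receives a map from
$D(Z,Z)=Z\times\A^1$.  We write $U/Z$ for the cofiber of
$\Sus Z\to\Sus U$.

\begin{lemma}\label{le:cone}
There is an isomorphism, natural in the pair $(U,Z)$,
$$
\Sus D(U,Z)\cong\Sus U\oplus\Sigma^{1,1}(U/Z).
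$$
\end{lemma}
\begin{proof}
Apply $\Sus$ to the functorial square
$$
\begin{array}{ccc}
Z\times\G_m&\longrightarrow&Z\times\A^1\\
\downarrow&&\downarrow\\
U\times\G_m&\longrightarrow&D(U,Z).
\end{array}
$$
In each row, the complement of the open subscheme is the smooth
divisor $t=0$, whose normal bundle is trivialized by $t$.  By homotopy
purity \cite{mv}, the cofibers of the rows are $\Sigma^{2,1}\Sus Z$
and $\Sigma^{2,1}\Sus N$.  The map between them is induced by the zero
section $Z\to N$, so it is an isomorphism.  Hence the square becomes a
pushout in $\SH(R)$.

The point $1\in\G_m$ splits $\Sus\G_m$ as $\one\oplus\Sigma^{1,1}\one$,
and the map to $\Sus\A^1=\one$ is the projection to the first summand.
The pushout is therefore the direct sum of the pushouts of
$$
\Sus U\leftarrow\Sus Z\xrightarrow{\ =\ }\Sus Z
\quad\text{and}\quad
\Sigma^{1,1}\Sus U\leftarrow\Sigma^{1,1}\Sus Z\to0 .\qedhere
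$$
\end{proof}

\subsection{Cubes}
By a {\em $d$-cube} we mean a strictly commutative diagram of smooth
affine schemes indexed by the poset $\{0,1\}^d$.  The empty scheme is
allowed.  The {\em total cofiber} of a cube is obtained by applying
$\Sus$ and taking cofibers in each of the $d$ directions in turn.

\begin{lemma}\label{le:cube}
The total cofiber of any cube splits off $\Sus V$ for some smooth
affine scheme $V$.
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial.  Regard a
$d$-cube as a morphism $Z_\alpha\to U_\alpha$ of $(d-1)$-cubes.
Choose a closed embedding $Z_\beta\subset\A^{n_\beta}$ for each index
$\beta$, and put
$$
U'_\alpha=U_\alpha\times\prod_{\beta\geq\alpha}\A^{n_\beta}.
$$
With the projections on the second factor, $U'$ is a $(d-1)$-cube, and
$U'\to U$ is an $\A^1$-equivalence at each index.  The maps
$Z_\alpha\to Z_\beta\subset\A^{n_\beta}$ lift $Z\to U$ to a morphism
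of cubes $Z\to U'$ which consists of closed immersions.

Now $\alpha\mapsto D(U'_\alpha,Z_\alpha)$ is a $(d-1)$-cube.  By
Lemma~\ref{le:cone}, its total cofiber has the $\Sigma^{1,1}$-suspension
of the total cofiber of the given $d$-cube as a direct summand.  The
induction hypothesis finishes the proof.
\end{proof}

\begin{proposition}\label{pr:models}
For every compact $F\in\SH(R)$ there is a smooth affine $R$-scheme $X$
with $F\preceq\cs{X}$.
\end{proposition}
\begin{proof}
We first reduce to a finite diagram of schemes.  Any spectrum $F$ is
the colimit of the sequence $\Sigma^{-2n,-n}\Sigma^\infty F_n$, where
the $F_n$ are its constituent pointed motivic spaces.  Moreover
$\Sigma^\infty F_n$ is a summand of $\Sus F_n$.  By compactness,
$F\preceq\Sus F_n$ for some $n$.

As a presheaf on smooth affine schemes, $F_n$ is a colimit of
representable presheaves.  Every small $\infty$-category receives a
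cofinal map from a poset \cite[\S4.2.3]{lurie}, so we may index this
colimit by a poset.  A colimit over a poset is the filtered colimit of
the colimits over its finite subposets.  Using compactness again, we
find a finite poset $A$ and a diagram $(V_\alpha)_{\alpha\in A}$ of
smooth affine schemes with
$$
F\preceq F':=\colim_{\alpha\in A}\Sus V_\alpha .
$$

Next we turn this diagram into a cube.  Let $A_+$ be $A$ together with
a new element $*$ comparable to no other, and put $V_*=\Spec R$.  For
a subset $I\subset A_+$ define
$$
Z_I=\begin{cases}
\Spec R&\text{if $I$ is empty,}\\
V_{\min I}&\text{if $I$ is a nonempty chain,}\\
\emptyset&\text{otherwise.}
\end{cases}
$$
For $I\supset I'$ there is an evident map $Z_I\to Z_{I'}$, and these
maps form a cube.  Its restriction to the nonempty subsets is the left
Kan extension of its restriction to the nonempty chains.  The map
$I\mapsto\min I$, from nonempty chains under reverse inclusion to
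$A_+$, is cofinal.  Indeed, the chains with $\min I\geq\alpha$ form
the barycentric subdivision of a poset with a least element, which is
contractible.  Hence
$$
\colim_{I\neq\emptyset}\Sus Z_I\cong F'\oplus\one .
$$
The total cofiber of the cube is the cofiber of
$F'\oplus\one\to\one$.  This map is the identity on the second
summand, so the cofiber is $F'[1]$.  By Lemma~\ref{le:cube},
$F\preceq\Sus V$ for some smooth affine $V$.

Finally, embed $V$ as a closed subscheme of some $\A^d$, and let $X$
be the total space of its normal bundle.  Then $\Sus X\cong\Sus V$.
Exact sequences of vector bundles split on affine schemes, so the
tangent bundle of $X$ is trivial of rank $d$.  By (P4),
$F\preceq\cs{X}$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:main}]
(a) Combine Proposition~\ref{pr:models} with Theorem~\ref{th:schemes}.

(b) Let $G$ be as in (a), and let $G_2$ be obtained by replacing each
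edge by two parallel edges, with variables $x_e'$ and $x_e''$.  Then
$Q_{G_2}(x',x'')=Q_G(x'+x'')$.  Hence
$$
X_{G_2}^+\cong\{(x,x')\in X_G\times\A^E:\
x_e'(x_e-x_e')\neq0\text{ for all }e\}.
$$
This scheme is built from $X_G$ by adjoining the variables $x_e'$ one
at a time.  Each step replaces a scheme $B$ by the complement in
$B\times\A^1$ of a closed subscheme finite over $B$.  By
Lemma~\ref{le:remove}, $\cs{X_G}\preceq\cs{X_{G_2}^+}$.  Since
$X_{G_2}^+\cong Y_{G_2}^+$, the claim follows from (P4).

(c) Let $G$ now be as in (b).  Stratify $Y_G$ by the set $S$ of edges
$e$ with $x_e=0$, as in \cite{stanley} and \cite[Section 2]{bb}.  The
stratum is empty if $S$ contains a cycle, and it is $Y^+_{G/S}$ if $S$
is a forest.  By (P2) and induction on the number of edges,
$\cs{Y_G^+}$ lies in the thick subcategory generated by the
$\cs{Y_{G/S}}$, where $S$ runs over the forests of $G$.

Let $H$ be a one-point union of these finitely many graphs $G/S$.
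Then $P_H$ is the product of the $P_{G/S}$, so $Y_H$ is the product of
the $Y_{G/S}$.  Each factor has a $\Z$-point: set $x_e=0$ on a
spanning tree and $x_e=1$ on the other edges.  So each factor is a
retract of $Y_H$, and by (P4) the graph $H$ has the required property.

It remains to treat a field $k$ algebraic over its prime field $k_0$.
By Proposition~\ref{pr:models}, a compact object of $\SH(k)$ splits
off $\cs{X'}$ for some affine $k$-scheme $X'$ of finite type.  This
scheme descends to an affine scheme $X_1$ over a subfield $k_1$ which
is finite over $k_0$.  Regarded as a $k_0$-scheme, $X_1$ is the base
change of an affine scheme $X$ of finite type over $\Z$.  Since
$k_1/k_0$ is separable, $k$ is a direct factor of $k_1\otimes_{k_0}k$.
So $X'$ is open and closed in $X\times\Spec k$, and $\cs{X'}$ is a
direct summand of the base change of $\cs{X}$.  The result follows by
base change from Theorem~\ref{th:schemes} and from the relations
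established in (b) and (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:motives}]
The functor $\SH(k)\to\DM(k,\Z)$ sends $\Sigma^{a,b}\Sus X$ to
$M(X)(b)[a]$.  A Chow motive is a summand of a twist and shift of
$M(X)$ with $X$ smooth and projective.  So the first assertion follows
from Theorem~\ref{th:main} applied to $\Sus X$.

By a theorem of Morel, $\DM(k,\Q)$ is a direct factor of the
rationalization of $\SH(k)$; see \cite[Chapter 16]{cd}.  In
particular, the functor $L:\SH(k)\to\DM(k,\Q)$ preserves colimits and
is essentially surjective.  Write a geometric motive $M$ as $L(F')$,
and write $F'$ as a filtered colimit of compact spectra.  As $M$ is
compact, it is a summand of $L(F)$ for some compact $F$.  Now apply
Theorem~\ref{th:main} to $F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:topology}]
A finite complex $K$, with a base point, defines a constant motivic
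space whose suspension spectrum is compact.  Apply
Theorem~\ref{th:main} and take the complex realization.  This sends
$\Sigma^{a,b}\Sigma^\infty K$ to $\Sigma^a\Sigma^\infty K$, and
$\Sus X_G$ to $\Sus X_G(\C)$.  For the last assertion, let $K$ be a
Moore space.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:conjectures}]
(a) Suppose that all the groups $K_n(X_G)$ are finitely generated.
The $K$-theory of smooth $\Z$-schemes is represented in $\SH(\Z)$ by a
$\Sigma^{2,1}$-periodic spectrum \cite[Chapter 13]{cd}.  So, for $U$
smooth over $\Z$, Theorem~\ref{th:main} exhibits each $K_n(U)$ as a
summand of a $K$-group of some $X_G$.  It is therefore finitely
generated.  If $X$ is closed in $\A^d$, apply this to $\A^d$ and to
$\A^d-X$.  Quillen's localization sequence \cite{quillen} then shows
that the groups $G_n(X)$ are finitely generated.  By localization
again, the same holds for every $X$ of finite type.  For regular $X$
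we have $K_n(X)=G_n(X)$.

(b) The source and target of the cycle map are functors on geometric
motives over $\overline{\Q}$, and the cycle map is induced by the
Hodge realization \cite{huber}.  So its surjectivity for all $i$ and
$j$ is preserved by shifts, Tate twists and direct summands.
Corollary~\ref{co:motives} now applies.

(c) Schur finiteness is preserved by the same three operations
\cite{mazza}, so Corollary~\ref{co:motives} applies again.
\end{proof}

\end{document}
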